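\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,thmtools,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\scrC}{\mathscr{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\title{A barrier for nonlinear flattenings of tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

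\begin{document}

\begin{abstract}
We study rank conditions on matrices which depend polynomially and equivariantly on a third order tensor. We prove that, if the source and the target of the matrix have a bounded number of tensor factors, then these conditions detect border rank only up to a constant times the largest dimension of the tensor. For $n\times n\times n$ tensors, they give no equations beyond border rank $(2+\eps)n$ unless the number of factors is $\Omega(\sqrt n/\log n)$, and they do not separate general orbits unless it is $\Omega(n/\log n)$. The last bound also holds for the degree of polynomial calculus proofs that two general tensors are not isomorphic.
\end{abstract}

\maketitle

\section{Introduction}

Many questions on tensors ask for a test which separates one orbit, or one invariant variety, from another. Lower bounds on border rank call for equations of the secant varieties $\sigma_r$ of the Segre variety, and the isomorphism problem calls for invariants of orbits. For $n\times n\times n$ tensors, $\sigma_r$ has equations of polynomial degree for $r$ up to a constant times $n^2$ \cite{KV}. The difficulty is to find conditions that can be written down and checked. This is the motivation for the characteristic numbers of \cite{CM} and the collineation varieties of \cite{GK}; see also \cite{GGK}.

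Most known tests are rank conditions. One attaches to a tensor $T$ a matrix $\Phi(T)$, which depends polynomially on $T$ and is equivariant under changes of bases, possibly after projecting $T$ to a smaller format. We call $\Phi$ a \emph{flattening of order at most $d$} if its source and target are built from tensors with at most $d$ indices. Examples include Strassen's equations \cite{Str}, Koszul and Young flattenings \cite{LO}, the $111$-equations \cite{JLP}, Kronecker--Koszul flattenings \cite{DM}, and the matrices computing the Hilbert functions of collineation varieties. A precise definition is given in \autoref{sec: preliminaries}.

Koszul flattenings give equations up to border rank about $2n$ \cite{Lan}. Linear maps cannot prove superlinear bounds \cite{EGOW,Gal}, and in fact they stop at $2n-1$ \cite{Lov}. This barrier leaves two possibilities open. First, it requires $\Phi$ to be linear, and Dole\v{z}\'alek and Micha{\l}ek \cite{DM} found nonlinear flattenings that separate secant varieties from cactus varieties. Second, it concerns only the estimate of $\rank\Phi(T)$ obtained by subadditivity. The actual rank on $\sigma_r$ could be smaller for another reason, as noted in \cite{Lov}.

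In this work, we prove a barrier for the actual rank of equivariant flattenings, linear or not. It is unconditional, and it allows arbitrary multiplicities in the source and in the target.
\begin{itemize}
\item In every format with largest dimension $n$, a flattening of order at most $d$ attains its maximal rank on a tensor of rank $O(nd\log d)$. In particular, flattenings of bounded order give no equations in the superlinear range. In the format $n\times n\times n$, the bound improves to $(2+\eps)n+O_\eps(d^2\log^2d)$. See \autoref{thm: secant}.
\item In the format $n\times n\times n$, an equivariant matrix with entries of degree at most $n/2$ whose rank drops on tensors of rank $(2+\eps)n$ has size $\exp(\Omega_\eps(\sqrt n))$. See \autoref{corol: size}.
\item There is one dense open set of $n\times n\times n$ tensors on which all flattenings of order at most $cn/\log n$ have constant rank, where $c>0$ is an absolute constant. Polynomial calculus of that degree cannot refute the isomorphism of any two tensors in this set. See \autoref{thm: orbits}.
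\end{itemize}
These statements follow from two results. We call a tensor \emph{$d$-regular} if it has only the obvious syzygies among tensors with at most $d$ indices. \autoref{thm: rigidity} shows that any two $d$-regular tensors define isomorphic systems of linear maps up to order $d$. \autoref{thm: existence} constructs $d$-regular tensors of small rank.

Derksen \cite{Der} introduced approximations of orbit problems by linear algebra of bounded degree, and our intertwiners are a variant of the morphisms in his approximate categories. For tuples of matrices up to simultaneous similarity, ranks of linear pencils do separate orbits \cite{DKMV}. Galesi, Grochow, Pitassi and She \cite{GGPS} proved a linear lower bound on the polynomial calculus degree for special pairs of tensors obtained by reductions; our bound concerns general pairs. An exponential lower bound under a different symmetry assumption appears in \cite{LR}, and homogeneity properties of tensors in infinite dimension are studied in \cite{HS}.

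The proof of \autoref{thm: rigidity} is modelled on the uniqueness of tilting modules \cite{Rin} over a triangular category \cite{SS}. The proof of \autoref{thm: existence} uses a local positivity argument in the style of Garland \cite{Gar}, and the moment method for Gaussian matrices with operator coefficients \cite{HT,Buc}. We give all these arguments in full.

\section{Preliminaries}\label{sec: preliminaries}

We work with complex vector spaces $V_1,V_2,V_3$ of dimensions $n_1\le n_2\le n_3$, and we set $V_{-i}=V_i^*$. Let $G=\GL(V_1)\times\GL(V_2)\times\GL(V_3)$, and let $\sigma_r\subseteq V_1\otimes V_2\otimes V_3$ be the closure of the set of tensors of rank at most $r$. Representations are rational and finite-dimensional. We write $A^\dagger$ for the Hermitian adjoint of an operator and $\|A\|$ for its operator norm. A \emph{Gaussian} array has independent standard complex Gaussian entries. Throughout, $d\ge2$.

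A \emph{word} is a finite set $X$ whose elements, called \emph{slots}, have colors in $\{\pm1,\pm2,\pm3\}$. Let $V^X$ be the tensor product with one factor $V_c$ for each slot of color $c$. The word $\bar X$ is obtained by changing the sign of all colors, so that $V^{\bar X}=(V^X)^*$. Bijections of words are always assumed to preserve colors.

A representation of $G$ has \emph{order at most $d$} if it is a direct summand of a finite direct sum of spaces $V^X$ with $|X|\le d$. A \emph{flattening of order at most $d$} is a $G$-equivariant polynomial map
\[
\Phi:V_1\otimes V_2\otimes V_3\to\Hom(E,F),
\]
where $E$ and $F$ have order at most $d$. We say that a matrix of polynomials $\Phi$ \emph{gives equations for} $\sigma_r$ if its maximal rank on $\sigma_r$ is smaller than its maximal rank on the whole space.

\begin{example}
The Koszul flattening $\Lambda^pV_1\otimes V_2^*\to\Lambda^{p+1}V_1\otimes V_3$ has order at most $p+2$. The map $\bigoplus_i\End(V_i)\to V_1\otimes V_2\otimes V_3$ computing the tangent space to the orbit of $T$ has order $3$. The collineation variety $\scrC^1_k(T)$ of \cite{GK} is parameterized by the $k\times k$ minors of the matrix of linear forms $T(V_1^*)$. Its Hilbert function in degree $m$ is the rank of a map $S^m(\Lambda^kV_2^*\otimes\Lambda^kV_3^*)\to S^{km}V_1$, which is a flattening of order at most $2km$.
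\end{example}

\subsection{Diagrams}

Let $u_i\in V_i\otimes V_{-i}$ be the identity of $V_i$. A \emph{diagram} $D:X\to Y$ is a partition of $\bar X\sqcup Y$ into pairs with colors $\{i,-i\}$ and triples with colors $\{1,2,3\}$. Placing $u_i$ on the pairs and $T$ on the triples defines a linear map $D_T:V^X\to V^Y$. Bijections are diagrams, and the transpose of a diagram is a diagram.

For $\{i,j,h\}=\{1,2,3\}$, let $\iota_h:V_{-h}\to V_i\otimes V_j$ be the contraction with $T$. An \emph{edge} of $X$ is a set $e$ of two slots of one of the following two kinds. It determines a shorter word $X/e$ and a \emph{raising map} $\iota_e:V^{X/e}\to V^X$.
\begin{itemize}
\item The colors of $e$ are $i,-i$. Then $X/e=X\setminus e$, and $\iota_e$ inserts $u_i$.
\item The colors of $e$ are distinct and positive, say $i,j$. Then $X/e$ is obtained by replacing $e$ with a new slot of color $-h$, and $\iota_e$ applies $\iota_h$ to this slot.
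\end{itemize}
The \emph{lowering maps} out of $V^X$ are the transposes of the raising maps into $V^{\bar X}$.

\begin{lemma}\label{lemma: diagrams}
The following statements hold.
\begin{enumerate}[(i)]
\item Every equivariant polynomial map $V_1\otimes V_2\otimes V_3\to\Hom(V^X,V^Y)$ is a linear combination of the maps $T\mapsto D_T$.
\item If $D,D'$ are composable, then $D'_TD_T=\lambda D''_T$, where the scalar $\lambda$ and the diagram $D''$ do not depend on $T$.
\item Every diagram factors, independently of $T$, as a sequence of lowering maps, followed by a bijection, followed by a sequence of raising maps.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is the first fundamental theorem of invariant theory for general linear groups, applied to the polarization of each homogeneous component. For (ii), all three indices of $T$ have positive color, so two copies of $T$ are never contracted with each other. Hence the only closed components of a composition are loops, and each contributes a factor $n_i$.

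For (iii), consider a part of the partition. If it has more slots in $\bar X$ than in $Y$, it is a composition of one or two lowering maps. If it has fewer, it is a composition of one or two raising maps. Otherwise it is an identity. Different parts act on different slots, so the lowering maps can be applied first.
\end{proof}

\section{Regular tensors}\label{sec: regular}

The raising maps satisfy some obvious relations. Two distinct edges $e,f$ of $X$ are \emph{compatible} in the following two cases. In each case, we define a word $X/ef=X/fe$ and a raising map $\kappa_{ef}:V^{X/ef}\to V^{X/e}$.
\begin{itemize}
\item The edges are disjoint. Then $X/ef=(X/e)/f$, and $\kappa_{ef}$ is the raising map of $f$.
\item The union $e\cup f$ consists of three slots with colors $1,2,3$. Then $X/ef=X\setminus(e\cup f)$, and $\kappa_{ef}$ inserts the identity $u_h$ in the slot of $f\setminus e$ and the new slot of $X/e$.
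\end{itemize}
We have $\iota_e\kappa_{ef}=\iota_f\kappa_{fe}$; in the second case, both sides insert $T$. This gives a complex
\begin{equation}\label{eqn: complex}
\bigoplus_{(e,f)\text{ compatible}}V^{X/ef}\xrightarrow{\ \partial_2\ }\bigoplus_{e}V^{X/e}\xrightarrow{\ \partial_1\ }V^X,
\end{equation}
where $\partial_1=\sum_e\iota_e$, and $\partial_2=\kappa_{ef}-\kappa_{fe}$ on the summand $(e,f)$. We say that $T$ is \emph{$d$-regular} if \eqref{eqn: complex} is exact in the middle for every word with $|X|\le d$. Exactness is a lower bound on $\rank\partial_1+\rank\partial_2$. Therefore the $d$-regular tensors form a $G$-invariant Zariski open set, possibly empty.

An \emph{$m$-intertwiner} from $T$ to $T'$ is a family of maps $\eta_X\in\End(V^X)$, for $|X|\le m$, such that
\[
\eta_YD_T=D_{T'}\eta_X\qquad\text{for every diagram $D:X\to Y$ with $|X|,|Y|\le m$.}
\]
It is \emph{invertible} if every $\eta_X$ is. An element of $G$ sending $T$ to $T'$ gives an invertible intertwiner. The next result produces one between tensors in different orbits.

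\begin{theorem}\label{thm: rigidity}
Let $T,T'\in V_1\otimes V_2\otimes V_3$ be $d$-regular and let $1\le m\le d$. Every $(m-1)$-intertwiner from $T$ to $T'$ extends to an $m$-intertwiner, and an invertible one has an invertible extension. In particular, there is an invertible $d$-intertwiner from $T$ to $T'$.
\end{theorem}

The proof relies on an elementary lifting lemma.

\begin{lemma}\label{lemma: lifting}
Let $W$ be a complex representation of a finite group. Let $U,U'\subseteq W$ be subrepresentations, and let $\pi:W\to M$ and $\pi':W\to M'$ be equivariant surjections. Let $\alpha:U\to U'$ and $\beta:M\to M'$ be equivariant maps with $\pi'\alpha=\beta\pi|_U$. Then there is an equivariant $\eta\in\End(W)$ with $\eta|_U=\alpha$ and $\pi'\eta=\beta\pi$. If $\alpha$ and $\beta$ are invertible, then $\eta$ can be chosen invertible.
\end{lemma}
\begin{proof}
Let $K=\ker\pi$ and $K'=\ker\pi'$. Choose invariant decompositions
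\[
K=(K\cap U)\oplus P,\qquad K'=(K'\cap U')\oplus P',\qquad W=U\oplus P\oplus Q.
\]
Define $\eta$ to be $\alpha$ on $U$, an equivariant lift of $\beta\pi$ on $Q$, and any equivariant map $P\to P'$ on $P$. It satisfies the two identities.

Suppose $\alpha$ and $\beta$ are invertible. Then $K\simeq K'$ by semisimplicity, and $\alpha$ maps $K\cap U$ onto $K'\cap U'$. Hence $P\simeq P'$, and we choose $\eta|_P$ to be an isomorphism. Then $\eta$ is an isomorphism from $K$ to $K'$ and induces $\beta$ on the quotients, so it is invertible.
\end{proof}

\begin{proof}[Proof of \autoref{thm: rigidity}]
Let $\eta$ be an $(m-1)$-intertwiner and let $|X|=m$. We use a prime for the objects attached to $T'$.

Let $U\subseteq V^X$ be the image of $\partial_1$. By regularity, $U$ is the cokernel of $\partial_2$. Since $\partial_2$ is built from diagrams between words of size less than $m$, the family $\eta$ induces a map $\alpha:U\to U'$ with $\alpha\iota_e=\iota'_e\eta_{X/e}$ for every edge $e$.

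Dually, consider the transpose of \eqref{eqn: complex} for the word $\bar X$. Its first map $\pi$ is the tuple of all lowering maps out of $V^X$. By regularity, the image $M$ of $\pi$ is the kernel of the second map, which is again built from diagrams between words of size less than $m$. Hence $\eta$ induces a map $\beta:M\to M'$.

By \autoref{lemma: diagrams}(ii), a raising map into $V^X$ followed by a lowering map out of $V^X$ is a multiple of a diagram between shorter words, with the same scalar for $T$ and $T'$. Therefore $\pi'\alpha=\beta\pi|_U$. All these maps are equivariant for the finite group $\Aut(X)$, because $\eta$ commutes with bijections. Moreover, $\alpha$ and $\beta$ are invertible if $\eta$ is.

\autoref{lemma: lifting} gives an $\Aut(X)$-equivariant map $\eta_X$ which intertwines the raising maps into $V^X$ and the lowering maps out of $V^X$. We make this choice for one word in each isomorphism class of size $m$, and transport it along bijections. By \autoref{lemma: diagrams}(iii), the result is an $m$-intertwiner. The last statement follows by induction, starting from $\eta_\emptyset=1$.
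\end{proof}

We record the consequence for flattenings.

\begin{corollary}\label{corol: constant rank}
A flattening of order at most $d$ attains its maximal rank at every $d$-regular tensor.
\end{corollary}
\begin{proof}
Composing with an equivariant projection and an equivariant inclusion does not change the rank. So we may assume that the source and the target of the flattening $\Phi$ are direct sums of spaces $V^X$ with $|X|\le d$. By \autoref{lemma: diagrams}(i), the blocks of $\Phi$ are linear combinations of diagrams. If $T,T'$ are $d$-regular, an invertible $d$-intertwiner gives invertible matrices $A,B$ with $B\Phi(T)=\Phi(T')A$. Thus the rank is constant on the open set of $d$-regular tensors. If this set is nonempty, it meets the open set where the rank is maximal.
\end{proof}

\section{Regular tensors of small rank}\label{sec: existence}

In this section, we prove the following existence result.

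\begin{theorem}\label{thm: existence}
For every $0<\eps\le1$ there is a constant $C$ with the following property. If $n_1n_2\ge Cn_3\,d\log d$, then $V_1\otimes V_2\otimes V_3$ contains a $d$-regular tensor of rank at most
\[
(2+\eps)n_3+C(d\log d)^2.
\]
\end{theorem}

We first reduce regularity to a positivity condition on the edges through a single slot. We verify this condition for a random core of dimension $O(d\log d)$. We then attach the remaining basis vectors with rapidly decreasing weights, using about two rank one tensors for each basis vector of $V_3$.

\subsection{A positivity criterion}

A \emph{datum} consists of six Hermitian spaces $V_{\pm i}$, three linear maps $\iota_h:V_{-h}\to V_i\otimes V_j$ and three vectors $u_i\in V_i\otimes V_{-i}$. Here $V_{-i}$ is not required to be dual to $V_i$. A tensor defines a datum once we choose inner products on $V_i$ and on $V_i^*$, and these six choices are independent of each other.

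The maps $\iota_e$ and $\kappa_{ef}$ are defined for every datum. For edges $e,f$ of a word $X$, set
\[
H_{ef}=\begin{cases}\iota_e^\dagger\iota_f-\kappa_{ef}\kappa_{fe}^\dagger&\text{if $e,f$ are compatible,}\\ \iota_e^\dagger\iota_f&\text{otherwise, including $e=f$.}\end{cases}
\]
For a slot $s\in X$, let $H^{X,s}$ be the Hermitian block matrix indexed by the edges containing $s$, with off-diagonal blocks $H_{ef}$ and diagonal blocks $\frac12H_{ee}$. The datum is \emph{$d$-positive} if $H^{X,s}$ is positive definite for all $|X|\le d$ and $s\in X$. This condition is open in the Euclidean topology.

\begin{lemma}\label{lemma: positivity}
If the datum of $T$ is $d$-positive for some choice of inner products, then $T$ is $d$-regular.
\end{lemma}
\begin{proof}
Let $|X|\le d$. If $e,f$ are disjoint, they act on different tensor factors, so $\iota_e^\dagger\iota_f=\kappa_{ef}\kappa_{fe}^\dagger$ and $H_{ef}=0$. Every edge has two slots, and distinct edges share at most one. Hence the full matrix $H=(H_{ef})$ equals $\sum_sH^{X,s}$, and it is positive definite.

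Let $\psi=(\psi_e)\in\ker\partial_1$ be orthogonal to the image of $\partial_2$. Then $\kappa_{ef}^\dagger\psi_e=\kappa_{fe}^\dagger\psi_f$ for every compatible pair, so
\[
\langle\psi,H\psi\rangle=\|\partial_1\psi\|^2-\sum_{(e,f)\text{ compatible}}\|\kappa_{ef}^\dagger\psi_e\|^2\le0.
\]
Therefore $\psi=0$, and \eqref{eqn: complex} is exact.
\end{proof}

\subsection{The core}

Let $g=(g_{xyz})_{x,y,z\le2N}$ be an array of complex numbers. Its \emph{core datum} has $V_i=\bbC^N$ with orthonormal basis $v_x$, and $V_{-i}=\bbC^{2N}$ with orthonormal basis $w_x$. We set
\begin{equation}\label{eqn: core}
u_i=\frac1{\sqrt N}\sum_{x\le N}v_x\otimes w_x,\qquad\iota_1(w_x)=\frac1N\sum_{y,z\le N}g_{xyz}\,v_y\otimes v_z\quad(x\le2N).
\end{equation}
The maps $\iota_2$ and $\iota_3$ are defined in the same way, by fixing the second and the third index of $g$.

\begin{proposition}\label{prop: core}
There is an absolute constant $C$ such that, for $N\ge Cd\log d$, some array $g$ has a $d$-positive core datum.
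\end{proposition}

The proof is based on the following estimate.

\begin{lemma}\label{lemma: moments}
Let $p\le2N$ be a positive integer. Let $E_x:\calK\to\calH$ and $E'_x:\calK'\to\calH$ be finite families of maps of finite-dimensional Hermitian spaces. Suppose that
\[
\Big\|\sum_xE_x^\dagger E_x\Big\|\le2N,\qquad\Big\|\sum_xE_xE_x^\dagger\Big\|\le p,
\]
that the same bounds hold for the $E'_x$, and that $p\ge\log(2N\dim\calK)$. Let $G_x,G'_x$ be independent Gaussian matrices with $N$ rows and at most $2N$ columns, and set
\[
\Gamma=\frac1N\sum_xG_x\otimes E_x,\qquad\Gamma'=\frac1N\sum_xG'_x\otimes E'_x.
\]
Then $\bbE\|\Gamma'^\dagger\Gamma\|\le C\sqrt{p/N}$ for an absolute constant $C$.
\end{lemma}
\begin{proof}
Removing columns passes to a submatrix of $\Gamma'^\dagger\Gamma$, so we may assume that there are $M=2N$ columns. We have
\[
\|\Gamma'^\dagger\Gamma\|^{2p}\le\tr(\Gamma^\dagger\Gamma'\Gamma'^\dagger\Gamma)^p=\tr(A_1^\dagger B_1\cdots A_{2p}^\dagger B_{2p}),
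\]
where $(A_i,B_i)=(\Gamma,\Gamma')$ for odd $i$ and $(A_i,B_i)=(\Gamma',\Gamma)$ for even $i$. By Wick's formula, the expectation is a sum over permutations $\pi$ of $\{1,\dots,2p\}$, pairing $A_i^\dagger$ with $B_{\pi(i)}$. By independence, only permutations which reverse parity contribute. Each term is $N^{-4p}$ times a scalar factor times an operator factor.

The scalar factor counts the free row and column indices. It equals $N^{a}M^{b}$, where $a$ is the number of cycles of $\pi$, and $b$ is the number of cycles of $j\mapsto\pi(j+1)$, with indices modulo $2p$. Since $\pi$ has no fixed points, $a\le p$.

The operator factor is the trace of a product of the maps $E_x,E'_x$ and their adjoints, summed over one index $x$ for each pair. Give each pair an auxiliary tensor factor which records its index. Then the sum is a composition of $4p$ operators: the right member of each pair is a block column creating this factor, and the left member is a block row removing it. If $i\le\pi(i)$, the adjoint is on the left, and both operators have norm at most $\sqrt M$. If $\pi(i)<i$, both have norm at most $\sqrt p$. Hence the operator factor has absolute value at most
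\[
\dim\calK\cdot M^{2p}(p/M)^{\#\{i\,:\,\pi(i)<i\}}.
\]
If a cycle of $j\mapsto\pi(j+1)$ does not contain $2p$, its largest element $j$ satisfies $\pi(j+1)<j+1$. So the last exponent is at least $b-1$. Using $N^a\le(M/p)^pp^a$, the term of $\pi$ is at most
\[
\dim\calK\cdot N^{-4p}M^{3p+1}p^{-p-1}\cdot p^{a+b}
\]
in absolute value.

By Wick's formula again, the sum of $p^{a+b}$ over all permutations is $\bbE\tr(R^\dagger R)^{2p}$, where $R$ is a $p\times p$ Gaussian matrix. This is at most $p\,\bbE\|R\|^{4p}\le p(C_0p)^{2p}$ for an absolute constant $C_0$, by the standard tail bound for $\|R\|$ \cite[Thm.~4.4.5]{Ver}. Altogether,
\[
\bbE\|\Gamma'^\dagger\Gamma\|^{2p}\le2N\dim\calK\cdot(8C_0^2p/N)^p.
\]
Since $2N\dim\calK\le\exp(p)$, the claim follows by taking $2p$-th roots.
\end{proof}

\begin{proof}[Proof of \autoref{prop: core}]
If two distinct edges through $s$ both insert a vector $u_i$, then $H_{ee}$ is the identity and $\|H_{ef}\|=1/N$. If $s$ has negative color, all its edges are of this kind, so $H^{X,s}$ is positive definite for $N>2d$.

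Suppose $s$ has color $2$; the colors $1$ and $3$ are analogous. It is enough to consider the word $X$ consisting of $s$ and $d$ slots of each of the colors $1,3,-2$. Indeed, for every word of size at most $d$, the corresponding matrix is a principal submatrix of this one, up to tensor products with identity maps. We take $g$ Gaussian.

We first compute $\bbE H^{X,s}$. Its diagonal blocks are half the identity. Let $e=\{s,t\}$ and $f=\{s,t'\}$ be distinct edges.
\begin{itemize}
\item If $t,t'$ have the same color, then $\|\bbE H_{ef}\|\le1/N$. For a positive color, $N\,\bbE H_{ef}$ is the map which moves the content of the slot $t$ to the slot $t'$.
\item If exactly one of $t,t'$ has color $-2$, then $\bbE H_{ef}=0$ because $\bbE g=0$.
\item If $t,t'$ have colors $1,3$, then $\bbE\,\iota_e^\dagger\iota_f$ sends $v_x\otimes w_{x'}\in V_1\otimes V_{-1}$ to $\frac1N\delta_{xx'}\sum_{z\le N}v_z\otimes w_z$. It therefore equals $u_3u_1^\dagger=\kappa_{ef}\kappa_{fe}^\dagger$, and $\bbE H_{ef}=0$.
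\end{itemize}
Thus all eigenvalues of $\bbE H^{X,s}$ are at least $\frac12-3d/N$.

We now bound the fluctuation. For $c\in\{1,3,-2\}$, let $\Gamma_c$ be the block row of the maps $\iota_{\{s,t\}}$, where $t$ ranges over the slots of color $c$. Set $\calH=V^{X\setminus\{s\}}$ and $\calK_c=\bigoplus_tV^{X\setminus\{s,t\}}$. For $x\le N$, let $E_x:\calK_c\to\calH$ be the map which, on the summand of $t$, inserts the $x$-th basis vector in the slot $t$. Then $\|\sum E_xE_x^\dagger\|\le d$. The matrix $\sum E_x^\dagger E_x$ has diagonal blocks $N\cdot\mathrm{id}$ and off-diagonal blocks of norm at most $1$, so its norm is at most $N+d\le2N$. Moreover, $2N\dim\calK_c\le(2N)^{3d+2}$. Hence \autoref{lemma: moments} applies to these families with
\[
p=\lceil(3d+2)\log(2N)\rceil.
\]

For $c=1,3$, we have $\Gamma_c=\frac1N\sum_xG_x\otimes E_x$, where the $G_x$ are $N\times2N$ slices of $g$. For $c,c'\in\{1,3\}$, write $B(g',g)=\Gamma_{c'}(g')^\dagger\Gamma_c(g)$. Let $g'$ be an independent copy of $g$, and let $g^\pm=(g\pm g')/\sqrt2$, which are again independent and Gaussian. Since $B(g,g)-B(g',g')=B(g^+,g^-)+B(g^-,g^+)$, Jensen's inequality and \autoref{lemma: moments} give
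\begin{equation}\label{eqn: quadratic}
\bbE\big\|\Gamma_{c'}^\dagger\Gamma_c-\bbE\,\Gamma_{c'}^\dagger\Gamma_c\big\|\le2\,\bbE\|B(g',g)\|=O(\sqrt{p/N}).
\end{equation}

The row $\Lambda=\Gamma_{-2}=N^{-1/2}\sum_xv_x\otimes E_x$ is deterministic. We randomize it by the polar decomposition argument of \cite{MP}. Let $A$ be $N^{-1/2}$ times an $N\times N$ Gaussian matrix independent of $g$, acting on the slot $s$. Then $A\Lambda$ has the form required in \autoref{lemma: moments}, with Gaussian matrices having one column. Write $A=U|A|$. The matrix $U$ is a Haar unitary independent of $|A|$, and $\bbE|A|=\theta\cdot\mathrm{id}$ for a scalar $\theta$. The expected normalized traces of $|A|^2$ and $|A|^4$ are $1$ and $2$, so $\theta\ge1/\sqrt2$ by H\"older's inequality. For $c=1,3$, the operators $U^\dagger\Gamma_c$ and $\Gamma_c$ have the same distribution. Jensen's inequality, conditionally on $U$ and $g$, gives
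\begin{equation}\label{eqn: linear}
\bbE\|\Lambda^\dagger\Gamma_c\|=\bbE\|(U\Lambda)^\dagger\Gamma_c\|\le\sqrt2\,\bbE\|(A\Lambda)^\dagger\Gamma_c\|=O(\sqrt{p/N}).
\end{equation}

The maps $\kappa_{ef}$ occurring in $H^{X,s}$ do not depend on $g$, and passing to the block diagonal part of a matrix does not increase its norm. Therefore \eqref{eqn: quadratic} and \eqref{eqn: linear} imply $\bbE\|H^{X,s}-\bbE H^{X,s}\|=O(\sqrt{p/N})$. If $C$ is large enough, then $3d/N<1/4$, and the sum of these expectations over the three positive colors of $s$ is less than $1/4$. Some $g$ then makes all three matrices positive definite.
\end{proof}

\subsection{Attaching the remaining basis vectors}

The slices of the remaining basis vectors will be diagonal matrices. Their diagonals are taken from a subspace whose elements do not concentrate on few coordinates. The existence of such subspaces is standard.

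\begin{lemma}\label{lemma: spread}
Let $0<\rho<1/2$. There are constants $C$ and $\mu<1/2$ such that, for $\ell\ge Cd\log d$, some subspace $Z\subseteq\bbC^\ell$ of dimension $\lceil\rho\ell\rceil$ satisfies
\[
\sum_{a\in S}|z_a|^2\le\mu\|z\|^2\qquad\text{for all $z\in Z$ and $|S|\le d$.}
\]
\end{lemma}
\begin{proof}
Choose $\delta>0$ such that $\mu=\rho(1+\delta)^2/(1-\delta)^2<1/2$. Let $P$ be the orthogonal projection onto a uniformly random subspace $Z$ of the given dimension. For a fixed unit vector $v$ and large $\ell$, the probability that $\|Pv\|>(1+\delta)\sqrt\rho$ is at most $2\exp(-c\ell)$, with $c>0$ depending on $\rho$ and $\delta$ \cite[Lemma~5.3.2]{Ver}. Take a $\delta$-net in the unit sphere of each coordinate subspace $\bbC^S$ with $|S|=d$. These nets have at most $\ell^d(3/\delta)^{2d}$ points in total. For $C$ large, a union bound gives a subspace $Z$ such that $P$ has norm at most $\sqrt\mu$ on every $\bbC^S$. The statement follows by taking adjoints.
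\end{proof}

\begin{proof}[Proof of \autoref{thm: existence}]
Set
\[
\rho=\frac1{2+\eps},\qquad\ell=\lceil C_1d\log d\rceil,\qquad q=\lceil\rho\ell\rceil,\qquad N=20\ell,
\]
where $C_1$ is large enough for \autoref{prop: core} and \autoref{lemma: spread} to apply. Let $g$ and $Z$ be given by these two statements, and let $z^1,\dots,z^q$ be a basis of $Z$. For $C$ large, the hypothesis gives $n_1n_2\ge81\ell n_3$. In particular, $n_1\ge81\ell>2N$. Note that $q\ge\ell/3$.

Fix a basis $v_1,\dots,v_{n_i}$ of each $V_i$. We divide the indices $x>N$ in two ways. The \emph{blocks} are the consecutive intervals of length $\ell$, starting at $N+1$ and contained in $\{1,\dots,n_i\}$. A basis vector in a block has a \emph{position} in $\{1,\dots,\ell\}$. \emph{Generation} $0$ consists of the indices $N<x\le2N$, and generation $m\ge1$ consists of the indices $2N+(m-1)q<x\le2N+mq$. Set $\nu(x)=0$ for $x\le N$, and $\nu(x)=2m+1$ on generation $m$. The last generation is $J=\lceil(n_3-2N)/q\rceil\le n_3/q$.

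\smallskip
\noindent\emph{Choice of blocks.} For $m=1,\dots,J$, we choose a triple of blocks, one in each $V_i$, subject to two conditions. The blocks must consist of indices of generation less than $m$, and no two triples may share two blocks. The number of blocks of $V_i$ satisfying the first condition is
\[
\beta_i=\min\{\lfloor(n_i-N)/\ell\rfloor,\ 20+\lfloor(m-1)q/\ell\rfloor\},
\]
and $20\le\beta_1\le\beta_2\le\beta_3$. We claim that $\beta_1\beta_2\ge3m$. If $\beta_2$ equals the second term in the minimum, then $\beta_2\ge m/3$ and the claim holds. Otherwise, both $\beta_1$ and $\beta_2$ equal their first term, which is at least $n_i/(3\ell)$. Then $\beta_1\beta_2\ge9n_3/\ell\ge3J$. Each earlier triple excludes at most $3\beta_3$ triples, and $3(m-1)\beta_3<\beta_1\beta_2\beta_3$. So the choice is always possible.

\smallskip
\noindent\emph{The tensor.} For $a=1,\dots,\ell$, let $b_{i,m,a}\in V_i$ be the basis vector in position $a$ of the block chosen at step $m$, and let
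\[
c_{i,m,a}=\sum_{j=1}^qz^j_a\,v_{2N+(m-1)q+j}\in V_i,
\]
with the convention that $v_x=0$ for $x>n_i$. For $\tau>0$, define $T_\tau$ by
\begin{align*}
\sqrt N\,T_\tau={}&\frac1N\sum_{x,y,z\le2N}\tau^{\nu(x)+\nu(y)+\nu(z)}g_{xyz}\,v_x\otimes v_y\otimes v_z\\
&+\sum_{m=1}^J\tau^{2m}\sum_{a=1}^\ell\bigotimes_{i=1}^3(b_{i,m,a}+\tau c_{i,m,a}).
\end{align*}
Its rank is at most $4N^2+\ell J\le1600\ell^2+(2+\eps)n_3$, which is the required bound. It remains to prove that $T_\tau$ is $d$-regular for small $\tau$.

\smallskip
\noindent\emph{The limit datum.} Choose the inner products for which the $v_x$ are orthonormal in $V_i$, and the vectors $w_x=\sqrt N\tau^{-\nu(x)}v_x^*$ are orthonormal in $V_i^*$. In these bases, the datum of $T_\tau$ converges as $\tau\to0$. Indeed, $u_i=N^{-1/2}\sum_x\tau^{\nu(x)}v_x\otimes w_x$ tends to the vector in \eqref{eqn: core}. A basis vector $v_x$ of generation $m$ occurs as some $b_{i,m',a}$ only for $m'>m$, hence with a power of $\tau$ at least $2m+2>\nu(x)$. These terms disappear in the limit of $\iota_i(w_x)$. Thus, for $x\le2N$, the limit of $\iota_i(w_x)$ is given by \eqref{eqn: core}. For $x=2N+(m-1)q+j$ with $1\le j\le q$, the limit is
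\begin{equation}\label{eqn: code}
\iota_1(w_x)=\sum_{a=1}^\ell z^j_a\,b_{2,m,a}\otimes b_{3,m,a},
\end{equation}
and similarly for $\iota_2,\iota_3$. The vectors \eqref{eqn: code} are linearly independent, because different steps use different pairs of blocks. By \autoref{lemma: positivity} and openness, it suffices to show that the limit datum is $d$-positive.

\smallskip
\noindent\emph{Positivity.} Let $|X|\le d$ and $s\in X$. If $s$ has negative color, we conclude as in \autoref{prop: core}. Suppose $s$ has positive color. Call $v_x$ with $x\le N$, and $w_x$ with $x\le2N$, the \emph{core vectors}. For an edge $e\ni s$, split $V^{X/e}$ into two orthogonal parts. The \emph{outer part} is spanned by the basis tensors whose new slot holds some $w_x$ with $x>2N$; it is zero if $X/e$ has no new slot. The \emph{inner part} is spanned by the other basis tensors.

The map $\iota_e$ places core vectors in both slots of $e$ on the inner part, and in neither of them on the outer part. Moreover, $\kappa_{ef}^\dagger$ vanishes on the outer part when $e,f\ni s$. So $H^{X,s}$ is the direct sum of its restrictions to the inner and to the outer parts.

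The inner part splits further according to the subset $Y\subseteq X$ consisting of $e$ and of the slots outside $e$ which hold core vectors. All blocks of $H^{X,s}$ preserve $Y$. On the summand of $Y$, we obtain the matrix $H^{Y,s}$ of the core datum, tensored with an identity map. It is positive definite by the choice of $g$.

On the outer part, set $\phi_e=\iota_e\psi_e$. The quadratic form of $H^{X,s}$ is
\begin{equation}\label{eqn: outer}
\Big\|\sum_{e\ni s}\phi_e\Big\|^2-\frac12\sum_{e\ni s}\|\phi_e\|^2.
\end{equation}
For $e=\{s,t\}$, let $\Pi_e$ be the projection of $V^X$ onto the basis tensors in which $s$ and $t$ hold vectors with the same position, and no other slot holds a vector with that position. These projections are mutually orthogonal. By \eqref{eqn: code}, we have $\Pi_e\phi_f=0$ for $f\ne e$. Now fix basis vectors in the slots outside $e$, and one block for each slot of $e$. The corresponding coefficients of $\phi_e$, indexed by the common position, form an element of $Z$, and $\Pi_e$ deletes at most $d$ of them. Therefore
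\[
\Big\|\sum_{e\ni s}\phi_e\Big\|^2\ge\sum_{e\ni s}\|\Pi_e\phi_e\|^2\ge(1-\mu)\sum_{e\ni s}\|\phi_e\|^2.
\]
Since $\mu<1/2$ and $\iota_e$ is injective on the outer part, \eqref{eqn: outer} is positive definite.
\end{proof}

\section{Secant varieties and orbits}\label{sec: applications}

We now combine the results of \autoref{sec: regular} and \autoref{sec: existence}.

\subsection{Equations of secant varieties}

\begin{theorem}\label{thm: secant}
Let $\Phi$ be a flattening of order at most $d$ which gives equations for $\sigma_r\subseteq V_1\otimes V_2\otimes V_3$, where $n_1\le n_2\le n_3$.
\begin{enumerate}[(i)]
\item For every $0<\eps\le1$ there is a constant $C_\eps$, depending only on $\eps$, such that if $n_1n_2\ge C_\eps n_3\,d\log d$, then $r<(2+\eps)n_3+C_\eps(d\log d)^2$.
\item In every format, $r<Cn_3\,d\log d$ for an absolute constant $C$.
\end{enumerate}
\end{theorem}
\begin{proof}
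By \autoref{corol: constant rank}, $\sigma_r$ contains no $d$-regular tensor. So (i) follows from \autoref{thm: existence}.

For (ii), take $\eps=1$. If the hypothesis of (i) holds, then $n_3\ge C_\eps d\log d$, and $r<3n_3+n_3\,d\log d$. If it fails, then $r<n_1n_2<C_\eps n_3\,d\log d$, because every tensor has rank at most $n_1n_2$.
\end{proof}

Part (ii) also covers flattenings which are applied after projecting the three factors onto smaller spaces, as is usual for Koszul flattenings. Indeed, such a projection maps the tensors of rank at most $r$ onto the tensors of rank at most $r$ in the smaller format.

In the cubic format, the bound on the order implies a bound on the size.

\begin{corollary}\label{corol: size}
For every $0<\eps\le1$ there is $c>0$ with the following property. Let $n_1=n_2=n_3=n$ and $(2+\eps)n\le r\le n^2$. Let $E,F$ be any representations of $G$, and let $\Phi:V_1\otimes V_2\otimes V_3\to\Hom(E,F)$ be an equivariant polynomial map of degree at most $n/2$ which gives equations for $\sigma_r$. Then
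\[
\max\{\dim E,\dim F\}\ge\binom nm,\qquad m=\Big\lfloor\frac{c\sqrt r}{\log n}\Big\rfloor.
\]
In particular, the size of $\Phi$ is $\exp(\Omega_\eps(\sqrt n))$.
\end{corollary}
\begin{proof}
We may assume $1\le m\le n/4$. Consider an irreducible representation of $\GL_n$ of dimension less than $\binom nm$. Twist it by a power of the determinant so that $0$ is a most frequent entry of its highest weight $\lambda$. We claim that $\sum_j|\lambda_j|<m$.

If $\lambda$ has at least $m$ nonzero entries, then some union of its level sets has size between $m$ and $n-m$. So the Weyl orbit of $\lambda$ has at least $\binom nm$ elements, which is impossible. Suppose $\lambda$ has fewer than $m$ nonzero entries and $\sum_j|\lambda_j|\ge m$. Moving one unit from an entry of absolute value at least $2$ to a zero entry gives another weight of the representation. Repeating this, we reach a weight with exactly $m$ nonzero entries, and its Weyl orbit is again too large. This proves the claim.

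Now suppose $\dim E,\dim F<\binom nm$. By the claim, each irreducible summand of $E$ and $F$ is a character $\prod_i\det_i^{a_i}$ times a summand of some $V^X$, where $X$ has fewer than $m$ slots of colors $\pm i$ for each $i$. If $\Phi$ has a nonzero component between summands with exponents $a_i$ and $a_i'$, the action of the center of $G$ gives $n|a_i-a'_i|<n/2+2m\le n$. So the two characters agree. Therefore $\Phi$ is a direct sum of flattenings of order at most $3m$, twisted by characters, and one of them gives equations for $\sigma_r$. Since $3m\log(3m)\le3c\sqrt r$, for small $c$ this contradicts \autoref{thm: secant}(i), applied with $\eps/2$.
\end{proof}

\subsection{Separation of orbits}

For each color $c$, let $g_c$ be a matrix of indeterminates representing an endomorphism of $V_c$. Let $g^X$ be the corresponding tensor product acting on $V^X$. The \emph{isomorphism system} of $T,T'$ consists of the entries of
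\begin{equation}\label{eqn: system}
g^YD_T-D_{T'}g^X,
\end{equation}
where $D:X\to Y$ ranges over the diagrams with one part. It states that $g_{-i}$ is the inverse transpose of $g_i$ and that $(g_1\otimes g_2\otimes g_3)T=T'$. It also includes all the equations obtained by moving some of the $g_i$ to the other side.

A \emph{polynomial calculus refutation} of degree $d$ derives $1$ from the system by linear combinations and multiplications by variables, using only polynomials of degree at most $d$. This models Gr\"obner basis computations truncated at degree $d$ \cite{CEI}.

\begin{theorem}\label{thm: orbits}
There is $c>0$ such that the following holds for all large $n$, with $d=\lfloor cn/\log n\rfloor$. There is a dense $G$-invariant open subset of $\bbC^n\otimes\bbC^n\otimes\bbC^n$ such that any two of its elements $T,T'$ satisfy:
\begin{enumerate}[(i)]
\item $\rank\Phi(T)=\rank\Phi(T')$ for every flattening $\Phi$ of order at most $d$;
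\item the isomorphism system of $T,T'$ has no polynomial calculus refutation of degree at most $d$.
\end{enumerate}
\end{theorem}
We point out that a general pair of tensors is not isomorphic, because $\dim G=3n^2$.
\begin{proof}
For small $c$, the open set of $d$-regular tensors is nonempty by \autoref{thm: existence}. Part (i) follows from \autoref{corol: constant rank}.

For (ii), let $P_m$ be the space of polynomials of degree at most $m$ in the entries of the six matrices. Let $I_m\subseteq P_m$ be spanned by the entries of \eqref{eqn: system}, for all diagrams with $|X|,|Y|\le m$. Then $I_0=0$, and $I_3$ contains the isomorphism system. Tensoring a diagram with the identity of one slot shows that the product of a variable and an element of $I_{m-1}$ lies in $I_m$.

The map $\xi\mapsto(\xi(g^X))_{|X|\le m}$ identifies linear forms on $P_m$ with families of endomorphisms commuting with bijections. The forms vanishing on $I_m$ correspond to the $m$-intertwiners. By \autoref{thm: rigidity}, for $m\le d$, every linear form on $P_{m-1}$ vanishing on $I_{m-1}$ extends to a form on $P_m$ vanishing on $I_m$. Equivalently,
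\[
I_m\cap P_{m-1}=I_{m-1}\qquad(1\le m\le d).
\]
Thus an element of $I_d$ of degree less than $d$ lies in $I_{d-1}$, and its products with the variables lie in $I_d$. So $I_d$ contains every polynomial derivable in degree at most $d$. On the other hand, $I_d\cap P_0=I_0=0$, so $1\notin I_d$.
\end{proof}

\subsection{Characteristic numbers}

The degrees of the collineation varieties are not defined by flattenings of small order. For completeness, we show by a standard transversality argument that the characteristic numbers of \cite{CM} are subject to a similar bound.

Let $n_1=n_2=n_3=n$, and suppose that $L=\bbP T(V_1^*)$ contains an invertible matrix. The characteristic numbers of $T$ are the intersection numbers, on the strict transform of $L$ in the variety of complete collineations, of the divisors defined by the minors of each size. They include $\deg\scrC^1_k(T)$ multiplied by the degree of its parameterization.

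\begin{proposition}
If $r\ge2n-1$, a general element of $\sigma_r$ has the same characteristic numbers as a general tensor.
\end{proposition}
\begin{proof}
Write $T=\sum_{j=1}^ra_j\otimes b_j\otimes c_j$, and fix the $a_j$ and the $b_j$ in linearly general position. For $0\ne x\in V_1^*$, at least $n$ of the numbers $a_j(x)$ are nonzero. Hence $(c_1,\dots,c_r)\mapsto T(x)$ is a surjective linear map onto $V_2\otimes V_3$. By a dimension count on the incidence variety, for general $c_j$ the space $L$ has dimension $n-1$ and meets every rank stratum properly.

The variety of complete collineations is a fiber bundle over each rank stratum. So the part of the preimage of $L$ lying over singular matrices has dimension less than $n-1$. Since the preimage is cut out by $n^2-n$ equations, it coincides with the strict transform as a cycle. Its class is a power of the pullback of the hyperplane class, which does not depend on $T$. The same argument applies when $\sigma_r$ is the whole space.
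\end{proof}

\section{Future directions}

We do not know the optimal constants in \autoref{thm: secant}. The ordinary flattenings show that the coefficient $2+\eps$ in part (i) cannot be replaced by a number smaller than $1$. The value $2$ comes from the condition $\mu<1/2$ in \eqref{eqn: outer}, and it might be lowered by using the terms discarded in the proof of \autoref{lemma: positivity}. In part (ii), we do not know whether the dependence on $d$ is necessary. By part (i), a sequence of flattenings detecting larger and larger multiples of $n_3$ must have $n_1n_2/n_3=O(d\log d)$, or else $d\log d=\Omega(\sqrt{n_3})$. These are the two ranges in which new equations of this kind could still be found.

It would also be interesting to remove the logarithm in \autoref{thm: orbits}, and to determine the smallest order at which flattenings separate general orbits. For tensors with four or more factors, the argument of \autoref{sec: regular} would have to be modified. When the number of factors is even, the middle flattenings neither raise nor lower the length of a word.

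Finally, equivariance is essential in our proofs. They say nothing about arbitrary matrices of polynomials, or about methods which are not rank conditions, such as border substitution and the asymptotic spectrum. They do not decide whether $\sigma_r$ has an equation computable by a circuit of polynomial size for some superlinear $r$.

\end{document}
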